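\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[skip=0.45\baselineskip plus 2pt,indent=0pt]{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\ex}{ex}
\newcommand{\PI}[1]{\Pi^{(#1)}_\infty}

\title{\Large\bf Intervals of hypergraph Tur\'an densities below $2r!/r^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\PI r$ be the set of Tur\'an densities of arbitrary families of $r$-graphs, and put $\omega_r=r!/r^r$. We prove that there is an absolute constant $\delta>0$ such that $[(2-\delta)\omega_r,1]\subseteq\PI r$ for all $r\ge3$, and that $\PI3$ also contains an interval below $2/5$. This extends the interval $[4/9,1]$ of Li and Liu and refutes the conjecture of Liu and Mubayi that $4/9$ is the smallest non-jump for $3$-graphs. For all $r\ge4$, we show that $\omega_r$ is a non-jump and that $\PI r$ contains an interval below $1.01\,\omega_r$. Gu had shown that $\omega_r$ is a non-jump for $r\ge5$. The question of Erd\H{o}s whether $\omega_r$ is a jump now remains open only for $r=3$.
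\end{abstract}

\section{Introduction}

For $r\ge2$, an \emph{$r$-graph} is a family of $r$-element subsets, called edges, of a finite vertex set. If $\mathcal F$ is a family of $r$-graphs, then $\ex(n,\mathcal F)$ is the largest size of an $n$-vertex $r$-graph containing no member of $\mathcal F$, and
\[
 \pi(\mathcal F)\coloneqq\lim_{n\to\infty}\ex(n,\mathcal F)/\tbinom nr
\]
is its \emph{Tur\'an density}. We write $\PI r$ for the set of these numbers, where $\mathcal F$ may be infinite or empty.

By the Erd\H{o}s--Stone--Simonovits theorem, $\PI2$ consists of $1$ and the numbers $1-1/k$. For $r\ge3$, Erd\H{o}s~\cite{Erdos} showed that the least positive element of $\PI r$ is
\[
 \omega_r\coloneqq r!/r^r.
\]
A number $\alpha\in[0,1)$ is a \emph{jump} if some interval $(\alpha,\alpha+c)$ with $c>0$ avoids $\PI r$, and a \emph{non-jump} otherwise. Frankl and R\"odl~\cite{FR} found the first non-jumps. Erd\H{o}s offered \$500 for deciding whether $\omega_r$ is a jump.

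For $3$-graphs, Baber and Talbot~\cite{BT} found jumps above $\omega_3=2/9$, while the smallest known non-jump went down from $5/9$~\cite{FPRT} to $12/25$~\cite{YP} and then to $4/9=2\omega_3$~\cite{LM}. Liu and Mubayi~\cite{LM} conjectured that all numbers below $4/9$ are jumps and all numbers in $[4/9,1)$ are non-jumps. For $r\ge4$, Shaw~\cite{Shaw} showed that the Frankl--R\"odl method reaches $2\omega_r$ and cannot go lower. Gu~\cite{Gu} recently proved that $\omega_r$ itself is a non-jump when $r\ge5$; see the account in~\cite{GS}.

Liu and Pikhurko~\cite{LP} were the first to find an interval in $\PI r$: for each $r\ge3$, it contains $[1-\delta_r,1]$ for some $\delta_r>0$. Li and Liu~\cite{LL} then proved that $[4/9,1]\subseteq\PI3$ and carried this interval over to higher uniformities. Gillott and Shaw~\cite{GS} obtained long intervals for large $r$. Li, Liu and Mubayi proved that $[\omega_r,1]\subseteq\PI r$ for all sufficiently large $r$. This is reported in~\cite{LL2}, together with an AI-generated proof for all $r\ge18$. As far as we know, no non-jump below $2\omega_r$ has been found for $r=3$ or $r=4$.

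Our first theorem moves the terminal interval past $2\omega_r$. It adds to the results above when $3\le r\le17$.

\begin{theorem}\label{thm:main}
There is $\delta>0$ such that $[(2-\delta)\omega_r,1]\subseteq\PI r$ for every $r\ge3$. Moreover, $\PI3$ contains a non-degenerate interval inside $[8/21,\,2/5)$.
\end{theorem}

In particular, the first half of the conjecture of Liu and Mubayi is false. For $r\ge4$ we reach the threshold $\omega_r$ and find intervals close to it.

\begin{theorem}\label{thm:bottom}
For every $r\ge4$, the number $\omega_r$ is a non-jump for $r$-graphs, and $\PI r$ contains a non-degenerate interval inside $[\omega_r,\,1.01\,\omega_r]$.
\end{theorem}

Thus $3/32$ is a non-jump for $4$-graphs, which answers the question of Erd\H{o}s for $r=4$. We do not prove that $[\omega_r,1]\subseteq\PI r$ for all $r\ge4$, and we do not decide whether $2/9$ is a jump; see Section~\ref{sec:remarks}.

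The proofs run as follows. Theorem~\ref{thm:main} is based on the $3$-graph with edges $\{j-1,j,\ell\}$, where $j<\ell$. Its Lagrangian is small, and once its first vertex is given enough support, the optimal weights along it decay geometrically. Graphs inserted into its vertices then behave like the digits of a real number. Theorem~\ref{thm:bottom} is based on explicit $4$-graphs $G_N$ whose Lagrangian polynomials contain sums of squares indexed by a cycle of length $2N$. A weighting can beat a single edge only by occupying the entire cycle, and then it wins by very little. The passage from overlapping digits to an interval, and the recursion in Section~\ref{sec:comb}, are adapted from~\cite[Section~4]{LP}.

Section~\ref{sec:prelim} contains the basic tools. Section~\ref{sec:chain} produces the interval below $2/5$, and Section~\ref{sec:terminal} deduces Theorem~\ref{thm:main}. Theorem~\ref{thm:bottom} is proved in Section~\ref{sec:four}, which is independent of Sections~\ref{sec:chain} and~\ref{sec:terminal}. We close with open problems.

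\section{Preliminaries}\label{sec:prelim}

\subsection{Lagrangians}

For an $r$-graph $G$, let $p_G(\mathbf x)\coloneqq\sum_{e\in G}\prod_{v\in e}x_v$. The \emph{Lagrangian} $\lambda(G)$ is the maximum of $r!\,p_G$ over the simplex of probability vectors. We also use
\[
 \lambda^*(G)\coloneqq\lambda(G)/\omega_r=\max\Big\{p_G(\mathbf x)\colon \mathbf x\ge0,\ \sum_v x_v=r\Big\},
\]
so that a single edge has $\lambda^*=1$. We write $e_k$ for the $k$th elementary symmetric polynomial.

We quote two results. The second is used only for the part of Theorem~\ref{thm:main} above $4/9$ and in the lifting to $r\ge4$.

\begin{theorem}[\cite{BS}, {\cite[Corollary~4 and Theorem~24]{Pikhurko}}]\label{thm:closure}
For $r\ge3$, the set $\PI r$ is the closure of the set of Lagrangians of $r$-graphs.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1(iii) and Section~4]{LL}}]\label{thm:LL}
We have $[4/9,1]\subseteq\PI3$.
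\end{theorem}

The next three observations are standard. They follow from Lagrange multipliers, homogeneity and the AM--GM inequality, respectively.

\begin{fact}\label{fact:basic}
\begin{enumerate}
\item[(a)] If a homogeneous polynomial $f$ of degree $r$ attains its maximum over the simplex at $\mathbf x$, then $\partial_if(\mathbf x)\le rf(\mathbf x)$ for all $i$, with equality whenever $x_i>0$.
\item[(b)] Blowing up a vertex $i$ and placing an $r$-graph $D$ inside it adds $\lambda(D)x_i^r$ to the polynomial whose maximum is the Lagrangian.
\item[(c)] Adding one new vertex to all edges does not change $\lambda^*$. Hence $\alpha\omega_r\in\PI r$ implies $\alpha\omega_{r+1}\in\PI{r+1}$.
\end{enumerate}
\end{fact}

We also need a weighted form of the classical count of cyclic triangles in a tournament.

\begin{lemma}\label{lem:tournament}
For odd $m\ge3$, the $3$-graph $T_m$ of cyclic triangles of a regular tournament on $m$ vertices has $\lambda(T_m)=(1-m^{-2})/4$.
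\end{lemma}

\begin{proof}
Given a probability vector $\mathbf x$, let $o_v$ and $i_v$ be the total weights of the out-neighbours and in-neighbours of $v$, and put $s_k=\sum_vx_v^k$. The sum $\sum_vx_vo_vi_v$ counts transitive triples once and cyclic triples three times. As $o_vi_v\le(1-x_v)^2/4$, we get
\[
 2p_{T_m}(\mathbf x)=\sum_vx_vo_vi_v-e_3(\mathbf x)\le\frac{1-2s_2+s_3}4-\frac{1-3s_2+2s_3}6=\frac{1-s_3}{12}\le\frac{1-m^{-2}}{12}.
\]
Equality holds for the uniform vector.
\end{proof}

\subsection{Overlapping digits}

Let $D_0,D_1,\ldots$ be finite sets of reals, each with at least two elements. Let $R_j\coloneqq\max D_j-\min D_j$, and let $g_j$ be the largest difference between consecutive elements of $D_j$.

\begin{lemma}\label{lem:digits}
For each $n\ge1$, let $f$ and $w_0,\ldots,w_n\ge0$ be continuous functions on a compact set, all of which may depend on $n$. For $\mathbf d\in D_0\times\cdots\times D_n$, put
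\[
 \Phi_n(\mathbf d)\coloneqq\max\Big(f+\sum_{j=0}^nd_jw_j\Big).
\]
Suppose that all these values lie in $[\alpha,\beta]$. Suppose also that there are $c>0$ and $\gamma_n\to0$ such that, for all $n$ and $\mathbf d$, some maximizer satisfies
\[
 w_0\ge c,\qquad g_nw_n\le\gamma_n,\qquad\text{and}\qquad g_jw_j\le R_{j+1}w_{j+1}\quad\text{for }0\le j<n.
\]
Then the closure of the set of all values $\Phi_n(\mathbf d)$ contains a non-degenerate subinterval of $[\alpha,\beta]$.
\end{lemma}

\begin{proof}
Let $\mathbf d^-$ and $\mathbf d^+$ consist of the smallest and the largest digits. The interval $I_n=(\Phi_n(\mathbf d^-),\Phi_n(\mathbf d^+)]$ has length at least $cR_0$. Given $y\in I_n$, let $\mathbf d$ be the lexicographically first sequence with $\Phi_n(\mathbf d)\ge y$, and let $j$ be the last index with $d_j>\min D_j$. Fix a maximizer for $\mathbf d$ as in the statement. Lowering $d_j$ to the preceding element of $D_j$ costs at most $g_jw_j$ at this point.

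If $j<n$, raising $d_{j+1}$ from $\min D_{j+1}$ to $\max D_{j+1}$ recovers this loss, contrary to the choice of $\mathbf d$. So $j=n$. The lowered sequence has value below $y$, and hence $y\le\Phi_n(\mathbf d)<y+\gamma_n$. To finish, pass to a subsequence along which the endpoints of $I_n$ converge.
\end{proof}

\section{Construction of an interval below $2/5$}\label{sec:chain}

This section is devoted to the following statement.

\begin{theorem}\label{thm:seed}
The set $\PI3$ contains a non-degenerate interval inside $[8/21,\,124/315]$.
\end{theorem}

\subsection{The chain}

For a non-negative vector $\mathbf z=(z_0,\ldots,z_n)$, put $Z_j\coloneqq z_j+\cdots+z_n$. Given $\mathbf d\in[0,1/4]^{n+1}$, define
\[
 c_{\mathbf d}(\mathbf z)\coloneqq6\sum_{j=1}^{n-1}z_{j-1}z_jZ_{j+1}+\sum_{j=0}^nd_jz_j^3.
\]
The first sum corresponds to a ladder in the sense of~\cite{LL2}, in which the core of each spine vertex is its predecessor.

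\begin{lemma}\label{lem:chain-bound}
We have $c_{\mathbf d}(\mathbf z)\le\frac7{20}Z_0^3$.
\end{lemma}

\begin{proof}
Let $\mathbf z$ attain the maximum $\beta$ of $c_{\mathbf d}$ over the simplex. If only one coordinate is positive, then $\beta\le1/4$. Otherwise, let $i<j$ be the first two indices in the support, and put $Z=1-z_i-z_j$. Then
\[
 \partial_ic_{\mathbf d}\le6z_jZ+\tfrac34z_i^2\qquad\text{and}\qquad\partial_jc_{\mathbf d}\le6z_iZ+\tfrac32Z^2+\tfrac34z_j^2.
\]
Both derivatives equal $3\beta$ by Fact~\ref{fact:basic}(a). Adding them gives
\[
 \beta\le(1-Z)Z+\tfrac14Z^2+\tfrac18(1-Z)^2=\tfrac18+\tfrac34Z-\tfrac58Z^2\le\tfrac7{20}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:decay}
Suppose that $\mathbf z$ maximizes $6uz_0Z_1+c_{\mathbf d}(\mathbf z)$ among non-negative vectors with a given sum $Z_0$, where $u\ge Z_0/2>0$. Then $Z_j/3\le z_j\le2Z_j/3$ for $0\le j<n$.
\end{lemma}

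\begin{proof}
Put $z_{-1}=u$. We use induction on $j$, assuming that $z_{j-1}\ge Z_j/2>0$. Replace $z_j$ by a variable $x\in[0,Z_j]$, and rescale the later coordinates to have sum $Z=Z_j-x$. If they all vanish, choose their proportions arbitrarily. Up to an additive constant, the objective becomes
\[
 \varphi(x)=6z_{j-1}xZ+\alpha xZ^2+\beta Z^3+d_jx^3,
\]
where $\alpha\ge0$ and, by Lemma~\ref{lem:chain-bound}, $0\le\beta\le7/20$. We have
\[
 \varphi'(x)=6z_{j-1}(Z-x)+\alpha Z(Z-2x)-3\beta Z^2+3d_jx^2
\]
and $z_{j-1}\ge(x+Z)/2$. If $x<Z/2$, then $\varphi'(x)\ge3(Z^2-x^2)-\frac{21}{20}Z^2>0$. If $x>2Z$, then $\varphi'(x)\le-3(x^2-Z^2)+\frac34x^2<0$. Hence $Z_{j+1}/2\le z_j\le2Z_{j+1}$. This gives the assertion for $j$ and the hypothesis for $j+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:seed}}

Let $D\coloneqq\{\lambda(T_m)\colon m\text{ odd},\ 1201\le m\le2403\}$. By Lemma~\ref{lem:tournament}, the range of $D$ is at least $\frac3{16}\cdot1201^{-2}$ and its gaps are at most $1201^{-3}$. So the range is at least $216$ times the largest gap.

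\begin{construction}[The $3$-graph $H(\mathbf d)$]
Let $n\ge1$ and $\mathbf d\in D^{n+1}$. Take disjoint sets $U_0,\ldots,U_n$, where $U_j$ spans a copy of the $3$-graph $T_m$ with Lagrangian $d_j$. For $1\le j<\ell\le n$, add all triples meeting each of $U_{j-1}$, $U_j$ and $U_\ell$. Form seven parts: $U_0$, the union $U_1\cup\cdots\cup U_n$, and five new single vertices. Finally, add an apex vertex and join it to every pair of vertices from different parts.
\end{construction}

By Fact~\ref{fact:basic}(b), $\lambda\coloneqq\lambda(H(\mathbf d))$ is the maximum over the simplex of
\[
 6a\,e_2(x_1,\ldots,x_5,z_0,Z_1)+c_{\mathbf d}(\mathbf z),
\]
where $a$ is the weight of the apex. The first term alone gives $\lambda\ge\frac49\cdot\frac67=\frac8{21}$. Fix a maximizer, and put $w=x_1+\cdots+x_5$, $Z=Z_0$ and $b=w+Z=1-a$. Lemma~\ref{lem:chain-bound} yields
\begin{equation}\label{eq:top}
 \lambda\le3a\Big(b^2-\frac{w^2}5-\frac{Z^2}2\Big)+\frac7{20}Z^3.
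\end{equation}

We claim that $Z<2a$. Suppose not, and drop the term $w^2/5$ from~\eqref{eq:top}. For fixed $a$, the resulting function of $Z$ first decreases and then increases, so its maximum on $[2a,b]$ is at an endpoint. At $Z=2a$ it equals $3a-6a^2-a^3/5\le3/8$. At $Z=b$ it equals $(\frac32-\frac{23}{20}b)b^2\le200/529$. Both bounds are less than $8/21$, which proves the claim.

Now~\eqref{eq:top} and Cauchy's inequality give
\[
 \lambda\le3a\Big(b^2-\frac{w^2}5-\frac{4Z^2}{15}\Big)\le3ab^2\cdot\frac{31}{35}\le\frac{124}{315}.
\]
The edges avoiding $U_0\cup\cdots\cup U_n$ contribute at most $\frac49\cdot\frac45$ to $\lambda$, and the others contribute at most $3Z$. Therefore $Z\ge8/945$.

Lemma~\ref{lem:decay} applies with $u=a$. It shows that $z_0\ge Z/3$, that $z_n\le(2/3)^n$, and that $z_{j+1}\ge z_j/6$ for $j<n$. Thus Lemma~\ref{lem:digits} applies with $D_j=D$ and $w_j=z_j^3$, and Theorem~\ref{thm:seed} follows from Theorem~\ref{thm:closure}.\qed

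\section{Extending the terminal interval}\label{sec:terminal}

We first turn the interval of Theorem~\ref{thm:seed} into an interval ending at $4/9$, and then pass to higher uniformities.

\subsection{A left neighbourhood of $4/9$}

\begin{proposition}\label{prop:left}
There is $\delta_0>0$ such that $[4/9-\delta_0,\,4/9]\subseteq\PI3$.
\end{proposition}

The host graph below is a cone over a sparse $3$-graph, as in~\cite{LM}.

\begin{proof}
By Theorem~\ref{thm:seed}, there are $t_1<t_2<2/5$ with $[t_1,t_2]\subseteq\PI3$. Fix an integer $M$ with $M(t_2-t_1)\ge7$. For large $q$, put $m_q=\lfloor(q-M)/3\rfloor$ and fix disjoint triples $S_1,\ldots,S_{m_q}\subseteq\{M+1,\ldots,q\}$. For $0\le m\le m_q$ and $t\in[t_1,t_2]$, let $\Psi_{q,m}(t)$ be the maximum over the simplex of
\[
 6a\,e_2(x_1,\ldots,x_q)+t\sum_{i=1}^Mx_i^3+6\sum_{h=1}^m\prod_{i\in S_h}x_i.
\]
This is a Lagrangian whenever $t$ is one. By continuity and Theorem~\ref{thm:closure},
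\begin{equation}\label{eq:small-intervals}
 [\Psi_{q,m}(t_1),\Psi_{q,m}(t_2)]\subseteq\PI3.
\end{equation}

\begin{claim}\label{clm:equal}
As $q\to\infty$, every maximizer satisfies $x_i=(1+o(1))\frac2{3q}$, uniformly in $i$, $m$ and $t$.
\end{claim}

\begin{proof}[Proof of the claim]
Put $b=1-a$, so that the first term is $3ab^2-3a\sum_ix_i^2$. Split the indices into the groups $S_1,\ldots,S_m$ and singletons. Apart from the term $3ab^2$, a group of total weight $y$ contributes at most $y^2(\frac29y-a)$ if it is a triple, and at most $y^2(\frac25y-3a)$ if it is a singleton. If $a<1/4$, this gives
\[
 \Psi_{q,m}(t)\le\max\Big\{3ab^2,\ 2ab^2+\frac29b^3,\ \frac25b^3\Big\}\le\frac{27}{64}.
\]
But $\Psi_{q,m}(t)\ge\frac49(1-\frac1q)$. So $a\ge1/4$ for large $q$, and then $\Psi_{q,m}(t)\le3ab^2-\frac1{12}\sum y^2$, where the sum is over the groups. It follows that $a\to1/3$ and $x_*\coloneqq\max_ix_i\to0$.

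The partial derivative in $x_i$ lies between $6a(b-x_i)$ and $6a(b-x_i)+6x_*^2$. By Fact~\ref{fact:basic}(a), $a(x_*-x_i)\le x_*^2$ for every $i$, and the claim follows.
\end{proof}

At a maximizer for $\Psi_{q,m+1}(t_1)$, deleting the last triple costs $(6+o(1))(2/3q)^3$, while raising $t_1$ to $t_2$ gains at least $(7-o(1))(2/3q)^3$. So $\Psi_{q,m+1}(t_1)\le\Psi_{q,m}(t_2)$ for large $q$. The intervals~\eqref{eq:small-intervals} therefore cover $[\Psi_{q,0}(t_1),\Psi_{q,m_q}(t_2)]$.

By Claim~\ref{clm:equal} and by evaluating at $a=1/3$, $x_i=2/(3q)$, respectively,
\[
 \Psi_{q,0}(t_1)=\frac49\Big(1-\frac1q\Big)+O(q^{-3}),\qquad
 \Psi_{q,m_q}(t_2)\ge\frac49\Big(1-\frac1q\Big)+\frac{16}{27q^2}-O(q^{-3}).
\]
Since $16/27>4/9$, we have $\Psi_{q,m_q}(t_2)>\Psi_{q+1,0}(t_1)$ for all large $q$. The left endpoints tend to $4/9$ from below, and $\PI3$ is closed. This completes the proof.
\end{proof}

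\subsection{Lifting to higher uniformities}

We include a short transfer argument that preserves the left endpoint. Higher uniformities are also treated in~\cite{LL}, and we claim no novelty for the range above $2\omega_r$. The final step, deleting the lightest term, appears in~\cite[Lemma~9]{GS}.

\begin{lemma}\label{lem:lift}
Let $0<a\le4/9$ and $r\ge4$. If $[a,1]\subseteq\PI3$, then $[\frac92a\,\omega_r,1]\subseteq\PI r$.
\end{lemma}

\begin{proof}
Fix $m\ge r$. Let $\mathcal A$ be a set of square-free monomials of degree $r$ in $x_1,\ldots,x_m$. Let $\mathcal B$ be a non-empty set of monomials $x_i^3\prod_{j\in S}x_j$ with $i\notin S$ and $|S|=r-3$. Writing $\Sigma\mathcal A$ and $\Sigma\mathcal B$ for their sums, put
\[
 f_{\mathcal A,\mathcal B}(t)\coloneqq r!\max\Big(\Sigma\mathcal A+\frac t6\,\Sigma\mathcal B\Big),
\]
where the maximum is over the simplex.

If $t=\lambda(H)$ for a $3$-graph $H$, then $f_{\mathcal A,\mathcal B}(t)$ is the Lagrangian of an $r$-graph. Indeed, replace each index by a copy of $V(H)$, and let each factor $x_i$ choose a vertex and each factor $x_i^3$ choose an edge of $H$ in the $i$th copy. Hence $[f_{\mathcal A,\mathcal B}(a),f_{\mathcal A,\mathcal B}(1)]\subseteq\PI r$.

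Start with all possible monomials, and delete those of $\mathcal A$ one at a time. For $e\in\mathcal A$, there are $r\binom{r-1}2\ge12$ monomials in $\mathcal B$ that use only variables of $e$, and their geometric mean is $e$. Thus $\frac{1-a}6\Sigma\mathcal B\ge e$ everywhere on the simplex. It follows that $f_{\mathcal A\setminus\{e\},\mathcal B}(1)\ge f_{\mathcal A,\mathcal B}(a)$, so consecutive intervals intersect.

Once $\mathcal A$ is empty, repeatedly delete the monomial of $\mathcal B$ that is smallest at a maximizer. Each deletion keeps at least half of the value, and $a<1/2$, so consecutive intervals again intersect. We stop at a single monomial, for which $f_{\emptyset,\mathcal B}(a)=\frac92a\,\omega_r$. The first interval ends at or above $\lambda(K_m^{(r)})$, which tends to $1$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:left} and Theorem~\ref{thm:LL} give $[4/9-\delta_0,1]\subseteq\PI3$, where we may assume $\delta_0<4/9$. By Lemma~\ref{lem:lift}, the first assertion holds with $\delta=9\delta_0/2$. The second is Theorem~\ref{thm:seed}.
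\end{proof}

\section{A smooth sequence at the threshold}\label{sec:four}

The main step towards Theorem~\ref{thm:bottom} is the following.

\begin{theorem}\label{thm:GN}
There are $4$-graphs $G_N$ such that $\lambda^*(G_N)=1+\dfrac{1+o(1)}{2304\,N^6}$ as $N\to\infty$.
\end{theorem}

\subsection{The construction}

\begin{construction}[The $4$-graph $G_N$]
Let $N\ge2$. The vertices are $s,t,p,q,z$ together with $A=\{a_0,a_1,\ldots,a_N\}$ and $B=\{b_1,\ldots,b_N\}$. Each $v\in A\cup B$ has a successor $v^+$, given by the cycle $a_1\to b_1\to a_2\to\cdots\to b_N\to a_1$ and by $a_0^+=b_1$. The edges are:
\begin{enumerate}
\item[(i)] $\{t,a,u,v\}$, where $a\in A$, $u\in(B\setminus\{a^+\})\cup\{p,q\}$ and $v\in\{z,a^+\}$;
\item[(ii)] $\{s,b,u,v\}$, where $b\in B$, $u\in(A\setminus\{b^+\})\cup\{q\}$, $v\in\{z,p,b^+\}$ and $(u,v)\ne(q,p)$;
\item[(iii)] $\{s,t,p,q\}$.
\end{enumerate}
\end{construction}

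We denote the weight of a vertex by the same letter as the vertex. Let $X$ and $Y$ be the total weights of $A$ and $B$, and put
\[
 Q=p+q,\qquad F=pq,\qquad M=X+Y+Q+z,\qquad\sigma=s+t.
\]
Then $p_{G_N}=tU+sV+stF$, where
\[
 U=\sum_{a\in A}a\,(Y-a^++Q)(z+a^+),\qquad V=\sum_{b\in B}b\,\big((X-b^++q)(z+p+b^+)-F\big).
\]

\begin{lemma}\label{lem:crude}
We have $U,V\le M^3/27$. If $Q\ge M/3$, then $U,V\le Q(M-Q)^2/4$.
\end{lemma}

\begin{proof}
If $X>0$, then $U$ is a weighted average of the products $X(Y-a^++Q)(z+a^+)$. In each product, the three factors have sum $M$ and one of them is at least $Q$. For $V$, put $\alpha=X-b^+$ and $\beta=z+b^+$. The bracket equals $\alpha\beta+\alpha p+q\beta$, which is at most $\max\{(\alpha+Q)\beta,\alpha(\beta+Q)\}$. So $V$ is at most an average of products of the same kind. Hence $U,V\le\max_{Q\le y\le M}y(M-y)^2/4$.
\end{proof}

Suppose now that $M=3$, and write
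\[
 \xi=1-X,\qquad\eta=1-Y,\qquad k=Q-\eta,\qquad\kappa=q-\eta/2.
\]
Applying $uv=(\frac{u+v}2)^2-(\frac{u-v}2)^2$ to each summand of $U$ and $V$, we obtain
\begin{align}
 D\coloneqq1-U&=\frac{\xi^2(3+\xi)}4+\sum_{a\in A}a\,(a^+-k+\xi/2)^2,\label{eq:D}\\
 \Gamma\coloneqq V+F-1&=F\eta-\frac{\eta^2(3+\eta)}4-\sum_{b\in B}b\,(b^+-\kappa+\xi)^2.\label{eq:Gamma}
\end{align}
Note that $\xi,\eta\ge-2$, so $D\ge0$. In this notation,
\begin{equation}\label{eq:p}
 p_{G_N}=\sigma-tD+s\Gamma-s^2F+sF(\sigma-1).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:GN}}

For the lower bound, take $\eta=1/(6N^2)$ and $k=(1-\eta)/N$, and set
\[
 b_i=k,\quad a_i=k/2\quad(1\le i\le N),\qquad a_0=1-Nk/2,\qquad p=q=(k+\eta)/2,\qquad z=1-k.
\]
Then $M=3$, $\xi=0$ and $\kappa=k/2$, so the sums in~\eqref{eq:D} and~\eqref{eq:Gamma} vanish. Thus $D=0$, $F\sim1/(4N^2)$ and $\Gamma\sim1/(48N^4)$. With $s=\Gamma/(2F)$ and $t=1-s$, the total weight is $4$, and~\eqref{eq:p} gives
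\[
 \lambda^*(G_N)\ge1+\frac{\Gamma^2}{4F}=1+\frac{1+o(1)}{2304\,N^6}.
\]

For the upper bound, let $N$ be large and put $\lambda^*=\lambda^*(G_N)>1$. Fix an optimal weighting of total weight $4$. Since $tU+sV\le\sigma M^3/27\le1$, we have $stF>0$.

\begin{claim}\label{clm:one}
We have $\sigma>1$ and $Q<5M/9$.
\end{claim}

\begin{proof}[Proof of the claim]
By Fact~\ref{fact:basic}(a), the partial derivatives in $s$ and $t$ both equal $\lambda^*$. Hence $\sigma\lambda^*=\lambda^*+stF$, and so $\sigma>1$.

We may assume that $Q\ge M/3$. Put $u=(\sigma+Q)/2\le2$. Lemma~\ref{lem:crude} gives
\[
 1<\lambda^*\le\frac{\sigma Q(M-Q)^2}4+\frac{\sigma^2Q^2}{16}\le u^2(2-u)^2+\frac{u^4}{16}.
\]
For $4/3\le u\le2$, however,
\[
 1-\frac{u^4}{16}=(2-u)\frac{(2+u)(4+u^2)}{16}\ge\frac{65}{54}(2-u)\ge u^2(2-u)^2,
\]
because $u^2(2-u)\le32/27$. So $\sigma+Q<8/3$, and $Q/M<(8/3-\sigma)/(4-\sigma)<5/9$.
\end{proof}

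From now on, rescale the weighting so that $M=3$. Then $\sigma>1$, $Q<5/3$ and $F<25/36$. Also $p_{G_N}=\lambda^*\big(\frac{3+\sigma}4\big)^4$, where $\big(\frac{3+\sigma}4\big)^4\ge\sigma+\frac38(\sigma-1)^2$. Put $h=1-2F/3>0$. Since $sF(\sigma-1)-\frac38(\sigma-1)^2\le\frac23s^2F^2$, equation~\eqref{eq:p} yields
\begin{equation}\label{eq:key}
 0<\lambda^*-1\le s\Gamma-s^2Fh-tD.
\end{equation}
In particular, $\Gamma>0$. By~\eqref{eq:Gamma}, it follows that $\eta>0$ and
\begin{equation}\label{eq:Gamma-bound}
 0<\Gamma\le F\eta\Big(1-\frac{3\eta}{4F}\Big)\le\frac{F^2}3.
\end{equation}
Maximizing the right-hand side of~\eqref{eq:key} over $s$ gives
\begin{equation}\label{eq:excess}
 \lambda^*-1+tD\le\frac{\Gamma^2}{4Fh}\le\frac{F^3}{36h}.
\end{equation}
It remains to show that $F$ is small.

\begin{claim}\label{clm:two}
We have $F\le1/3$, $D<\dfrac{3\Gamma^2}{8F}\le\dfrac{\eta^2}8$, $X>0.92$, and $|\xi|\le\dfrac{3\Gamma}{4\sqrt F}<0.44\,\eta$.
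\end{claim}

\begin{proof}[Proof of the claim]
By~\eqref{eq:key} and~\eqref{eq:Gamma-bound}, $s<\Gamma/(Fh)\le F/(3h)$. So $th>(1-s)h>1-F$, and~\eqref{eq:excess} gives
\begin{equation}\label{eq:D-bound}
 D<\frac{\Gamma^2}{4F(1-F)}\le\frac{F^3}{36(1-F)}.
\end{equation}
Suppose that $F>1/3$. Then $Q\ge2\sqrt F>1$, and Lemma~\ref{lem:crude} shows that
\[
 D\ge\frac{(Q-1)^2(4-Q)}4\ge\frac7{12}\big(2\sqrt F-1\big)^2.
\]
If $F\le1/2$, this exceeds $0.013$, whereas~\eqref{eq:D-bound} gives $D<0.007$. If $1/2<F<25/36$, it exceeds $0.09$, whereas~\eqref{eq:D-bound} gives $D<0.04$. Hence $F\le1/3$.

Now~\eqref{eq:D-bound} gives $D<3\Gamma^2/(8F)\le1/648$. Since $3+\xi\ge1$, equation~\eqref{eq:D} implies $|\xi|<0.08$. Using~\eqref{eq:D} again, $\xi^2\le4D/2.92\le9\Gamma^2/(16F)$. The bounds in terms of $\eta$ follow from $\Gamma^2/F\le F\eta^2\le\eta^2/3$.
\end{proof}

By~\eqref{eq:D} and Claim~\ref{clm:two}, some $a\in A$ satisfies $|a^+-k+\xi/2|\le\sqrt{D/X}<0.37\,\eta$. Its successor $b_*\coloneqq a^+$ has
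\begin{equation}\label{eq:first}
 |b_*-k|\le0.6\,\eta.
\end{equation}
As $b_*\le Y=1-\eta$, we get $k\le1-0.4\,\eta<1$. Also, $\Gamma>0$ implies $\eta(3+\eta)<4F\le(k+\eta)^2$, where $k+\eta=Q\ge0$. Therefore $k>0$ and
\[
 \eta<\theta\coloneqq\frac{k^2}{3-2k}.
\]

The next claim carries weight from one vertex of $B$ to the next.

\begin{claim}\label{clm:three}
If $b\in B$ has weight at least $\theta$, then $b^{++}\ge k-\eta$.
\end{claim}

\begin{proof}[Proof of the claim]
We have $q=\kappa+\eta/2$ and $p=k-\kappa+\eta/2$. Substituting these into $F=pq$ gives
\[
 F\eta-\frac{\eta^2(3+\eta)}4=k\kappa\eta-\kappa^2\eta-\frac{(3-2k)\eta^2}4.
\]
Moreover, by the AM--GM inequality,
\[
 k\kappa\eta\le k\eta(b^++\xi)+b\,(b^+-\kappa+\xi)^2+\frac{k^2\eta^2}{4b}.
\]
Since $k^2/b\le3-2k$, equation~\eqref{eq:Gamma} yields $\Gamma\le k\eta(b^++\xi)\le\eta(b^++|\xi|)$. By Claim~\ref{clm:two}, the inequality $\sqrt F\ge F$, and~\eqref{eq:Gamma-bound},
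\[
 b^+\ge\frac\Gamma\eta\Big(1-\frac{3\eta}{4\sqrt F}\Big)\ge\frac\Gamma\eta\Big(1-\frac{3\eta}{4F}\Big)\ge\frac{\Gamma^2}{F\eta^2}.
\]
The term of~\eqref{eq:D} with $a=b^+$ now gives $(b^{++}-k+\xi/2)^2\le D/b^+<3\eta^2/8$. Thus $|b^{++}-k|\le(0.62+0.22)\eta<\eta$.
\end{proof}

We check that Claim~\ref{clm:three} applies to $b_*$. If $k\le3/4$, then $\theta\le k/2$, and hence
\begin{equation}\label{eq:continue}
 k-\eta\ge k/2\ge\theta.
\end{equation}
If $k>3/4$, then $k-\theta=\frac{3k(1-k)}{3-2k}\ge\frac32(1-k)\ge0.6\,\eta$. In both cases,~\eqref{eq:first} gives $b_*\ge\theta$.

The vertices $b_*$ and $b_*^{++}$ are distinct, so $2k-1.6\,\eta\le Y=1-\eta$. As $\eta<4F/3\le4/9$, this forces $k<3/4$. Thus~\eqref{eq:continue} holds, and we may apply Claim~\ref{clm:three} all the way around the cycle. Every vertex of $B$ therefore has weight at least $k-\eta\ge k/2$.

It follows that $k\le2/N$ and $\eta<\theta\le k^2\le4/N^2$. Hence $Q=(k-\eta)+2\eta\le(1+o(1))/N$, and $F\le(1+o(1))/(4N^2)$. Substituting this into~\eqref{eq:excess} gives $\lambda^*-1\le(1+o(1))/(2304N^6)$.\qed

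\subsection{Proof of Theorem~\ref{thm:bottom}}\label{sec:comb}

By Fact~\ref{fact:basic}(c), it suffices to treat $r=4$. Theorems~\ref{thm:closure} and~\ref{thm:GN} show that $\omega_4$ is a non-jump. To obtain the interval, we use the recursion of~\cite[Section~4]{LP} with a single edge as the pattern.

For a large integer $N_0$, let
\[
 D_j\coloneqq\{\lambda^*(G_N)\colon4^jN_0\le N\le2\cdot4^jN_0\}.
\]
By Theorem~\ref{thm:GN}, $R_{j+1}$ has order $(4^jN_0)^{-6}$, while $g_j=o((4^jN_0)^{-6})$ as $N_0\to\infty$, uniformly in $j$. So we can fix $N_0$ such that, for all $j\ge0$,
\[
 g_j\le6^{-4}R_{j+1}\qquad\text{and}\qquad1<\max D_{j+1}<\min D_j\le\max D_j<256/255.
\]

\begin{construction}[The $4$-graphs $K_j$]
Let $\mathbf d\in D_0\times\cdots\times D_n$, and let $K_{n+1}$ be a single vertex. For $j=n,\ldots,0$, take four disjoint parts: a copy of $K_{j+1}$, a copy of a graph $G_N$ with $\lambda^*(G_N)=d_j$, and two single vertices. Obtain $K_j$ by adding all $4$-sets that meet every part.
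\end{construction}

Put $v_j=\lambda^*(K_j)$. Then $v_{n+1}=0$ and, by Fact~\ref{fact:basic}(b),
\begin{equation}\label{eq:rec}
 v_j=\max\big(256\,x_1x_2x_3x_4+v_{j+1}x_1^4+d_jx_2^4\big),
\end{equation}
where the maximum is over the simplex. For $d>0$, define
\[
 \mu(d)\coloneqq\max_{x_1<1}\frac{256\,x_1x_2x_3x_4+dx_2^4}{1-x_1^4}.
\]
The quotient tends to $0$ as $x_1\to1$, so the maximum is attained. Any maximizer has $x_2>0$, so $\mu$ is strictly increasing. By~\eqref{eq:rec}, if $v_{j+1}<\mu(d_j)$, then $v_{j+1}<v_j\le\mu(d_j)$. Since $d_0>\cdots>d_n$, downward induction shows that $v_j>v_{j+1}$ for all $j\le n$. Also $v_j\ge1+d_j/256>d_j$.

Every maximizer in~\eqref{eq:rec} therefore has four positive coordinates. Fact~\ref{fact:basic}(a) and the AM--GM inequality give, for each $i$,
\[
 4x_i(1-x_i^3)\le4v_jx_i(1-x_i^3)\le256\,x_1x_2x_3x_4\le256\,x_i\Big(\frac{1-x_i}3\Big)^3.
\]
Thus $1+x_i+x_i^2\le\frac{64}{27}(1-x_i)^2$, which forces $x_i<0.26$. As this holds for all $i$, we also have $x_i>0.22$. Now~\eqref{eq:rec} yields $v_j\le1+2(0.26)^4v_j$, so $1<v_j<1.01$.

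Unfolding the recursion writes $v_0$ as $\max(f+\sum_jd_jw_j)$ over a simplex, where $w_j$ is the fourth power of the weight of the copy of $G_N$ at level $j$. At a maximizer,
\[
 w_0\ge0.22^4,\qquad w_n\le0.26^{4n},\qquad\text{and}\qquad\frac{w_{j+1}}{w_j}\ge\Big(\frac{0.22^2}{0.26}\Big)^4>6^{-4}.
\]
Lemma~\ref{lem:digits} and Theorem~\ref{thm:closure} give a non-degenerate interval in $\PI4\cap[\omega_4,1.01\,\omega_4]$.\qed

\section{Concluding remarks}\label{sec:remarks}

$\bullet$ The natural common strengthening of our theorems for $r\ge4$ is the complete determination of $\PI r$. It is reported for $r\ge18$ in~\cite{LL2}, and its analogue for $r=3$ is false by~\cite{BT}. We were unable to settle the remaining cases.

\begin{problem}
Is $\PI r=\{0\}\cup[\omega_r,1]$ for every $4\le r\le17$?
\end{problem}

By Theorems~\ref{thm:main} and~\ref{thm:bottom}, any gap above $\omega_r$ has both endpoints in $(\omega_r,(2-\delta)\omega_r]$. The constant $\delta$ and the lengths of our intervals are very small, and we have not tried to optimize them.

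\medskip

$\bullet$ For $3$-graphs, the infimum of the non-jumps lies in $[2/9,\,124/315)$. Our construction at the threshold does not apply here. It uses one vertex of each edge of type (i) or (ii) to select between two different $3$-uniform links, and so it needs uniformity at least $4$.

\begin{problem}[Erd\H{o}s]
Is $2/9$ a jump for $3$-graphs?
\end{problem}

\begin{thebibliography}{99}\small

\bibitem{BT} R.~Baber and J.~Talbot. Hypergraphs do jump. \emph{Combin. Probab. Comput.}, 20:161--171, 2011.

\bibitem{BS} W.~G. Brown and M.~Simonovits. Digraph extremal problems, hypergraph extremal problems, and the densities of graph structures. \emph{Discrete Math.}, 48:147--162, 1984.

\bibitem{Erdos} P.~Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.}, 2:183--190, 1964.

\bibitem{FPRT} P.~Frankl, Y.~Peng, V.~R\"odl, and J.~Talbot. A note on the jumping constant conjecture of Erd\H{o}s. \emph{J. Combin. Theory Ser. B}, 97:204--216, 2007.

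\bibitem{FR} P.~Frankl and V.~R\"odl. Hypergraphs do not jump. \emph{Combinatorica}, 4:149--159, 1984.

\bibitem{GS} B.~Gillott and B.~Randall Shaw. A note on hypergraph non-jumps. arXiv:2612.05804, 2026.

\bibitem{Gu} Q.~Gu. Counterexamples to Erd\H{o}s Problem 1075. Preprint, 2026; cited from~\cite{GS}.

\bibitem{LL} H.~Li and X.~Liu. On possible Tur\'an densities under general uniformity conditions. arXiv:2610.07049, 2026.

\bibitem{LL2} H.~Li and X.~Liu. On the structure of uniform Tur\'an densities. Another version of arXiv:2610.07049, 2026.

\bibitem{LM} X.~Liu and D.~Mubayi. The number $4/9$ is a non-jump for $3$-graphs. arXiv:2605.13567, 2026.

\bibitem{LP} X.~Liu and O.~Pikhurko. Intervals of hypergraph Tur\'an densities. arXiv:2605.25914, 2026.

\bibitem{Pikhurko} O.~Pikhurko. On possible Tur\'an densities. \emph{Israel J. Math.}, 201:415--454, 2014.

\bibitem{Shaw} B.~Randall Shaw. Minimal hypergraph non-jumps. \emph{European J. Combin.}, 137:104400, 2026.

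\bibitem{YP} Z.~Yan and Y.~Peng. Non-jumping Tur\'an densities of hypergraphs. \emph{Discrete Math.}, 346:113195, 2023.

\end{thebibliography}
\end{document}
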